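\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand\N{\mathbb N}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\newcommand\ep\varepsilon
\newcommand\ph\varphi
\newcommand\Si\Sigma
\newcommand\pe{\mathrel{+}=}
\newcommand\me{\mathrel{-}=}
\newcommand\op[1]{\mathsf{#1}}
\DeclareMathOperator\New{New}
\DeclareMathOperator\conv{conv}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Non-elementary lower bounds for Reznick certificates]{Non-elementary lower bounds for Reznick certificates via test states and martingales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Reznick from 1995, multiplication by a suitable power of $x_1^2+\dots+x_n^2$ turns any positive definite form into a sum of squares. Many forms with real zeros have this property too, but the general methods for establishing it give no estimate for the exponent. We prove that no elementary estimate exists. There are quartic forms in $n$ variables with bounded integer coefficients whose least exponent is finite and at least a tower of exponentials of height linear in $n$. The same lower bound holds for all positive definite multipliers, and for the certificates of Putinar and Schm\"udgen on the ball and the cube. Moreover, it is \textsc{Tower}-hard to decide whether a nonnegative quartic has a Reznick certificate, or whether it is a sum of squares of formal power series. Hence no algorithm with elementary running time recognizes finite convergence of the sum-of-squares hierarchy on the sphere. The certificates are obtained from test states. The lower bounds come from a random walk on the vertices of the Newton polyhedron of an arbitrary certificate.
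\end{abstract}

\maketitle

\section{Introduction}

Let $\N_0=\{0,1,2,\dots\}$, let $\R[x]=\R[x_1,\dots,x_n]$, and let $\Si$ be the cone of sums of squares in the polynomial ring at hand. For $a\in\N_0^n$ we write $x^a=x_1^{a_1}\cdots x_n^{a_n}$ and $|a|=a_1+\dots+a_n$. Vectors are compared coordinatewise. We set
\[T_0:=1,\qquad T_{k+1}:=2^{T_k}.\]
A bound is called \emph{elementary} if it is a tower of exponentials of fixed height in its parameters.

Artin's solution of Hilbert's 17th problem \cite{art} provides, for each nonnegative form $f$, a form $h\ne0$ with $hf\in\Si$. Lombardi, Perrucci and Roy \cite{lpr} bounded the degree of $h$ by a tower of five exponentials in $n$ and $\deg f$. In optimization one prefers a multiplier that is known in advance. We call a form $f$ \emph{Reznick-certifiable} if
\begin{align}\label{cert}
(x_1^2+\dots+x_n^2)^r f\in\Si
\end{align}
for some $r\in\N_0$, and we write $r(f)$ for the least such $r$. If $f$ is a quartic with minimum $0$ on the unit sphere, then $r(f)$ is the first level at which the semidefinite lower bounds
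\begin{align}\label{hierarchy}
\max\Big\{\lambda\ \Big|\ \Big(\sum x_i^2\Big)^r\Big(f-\lambda\Big(\sum x_i^2\Big)^2\Big)\in\Si\Big\}
\end{align}
reach this minimum.

Reznick \cite{rez3} proved that positive definite forms are Reznick-certifiable. He bounded $r(f)$ polynomially in $n$, $\deg f$ and the ratio of the maximum to the minimum of $f$ on the sphere. For later quantitative work under strict positivity, see \cite{ff,opt}.

For forms with real zeros, a certificate may or may not exist. It exists for all nonnegative ternary forms \cite{sch2}. Schweighofer and Vargas \cite{sv} derived from the theory of pure states \cite{bss} a criterion that copes with infinitely many zeros. With it they certified the quartics attached to copositive matrices of size five and to the stability number of a graph. Their proofs give no bound on $r(f)$. For graphs, Baek and Vargas \cite{bv} have since proved the linear bound conjectured by de Klerk and Pasechnik. One may therefore hope that a form with small coefficients has a certificate of moderate degree whenever it has one at all. We show that this is false.

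\subsection*{The degree of certificates.}

No bound on $r(f)$ can depend on $n$ and $\deg f$ alone \cite{rez4,ddgh}; see also \cite{sch1}. The examples behind this fact have degenerating coefficients, so they are compatible with a good bound in terms of the bit size of $f$. Our first main result excludes every elementary bound of that kind. Let $o:=(1,0,\dots,0)$.

\begin{thm}\label{main-degree}
There is a constant $C$ with the following property. For each $k\ge1$ there is a quartic form $f$ in at most $Ck$ variables, with integer coefficients of absolute value at most $C$, such that
\begin{enumerate}[(a)]
\item $f$ is Reznick-certifiable, and
\item every form $h$ with $h(o)\ne0$ and $hf\in\Si$ has degree at least $2T_k$.
\end{enumerate}
In particular, $T_k\le r(f)<\infty$.
\end{thm}

Thus the elementary bound for Hilbert's 17th problem is lost when the denominator has to be nonzero at one prescribed point, even if such a denominator exists. The same quartics give lower bounds for the representations of Putinar and Schm\"udgen, for instance on the unit ball or on the cube $[-1,1]^n$.

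\begin{cor}\label{main-putinar}
The form $f$ in Theorem \ref{main-degree} can be chosen so that its dehomogenization $\tilde f:=f(1,\cdot)$ lies in every Archimedean quadratic module, while every representation $\tilde f=\sum_j w_jp_j^2$ with polynomials $w_j,p_j$ and $w_j(0)>0$ has $\max_j\deg p_j\ge T_k$.
\end{cor}

\subsection*{Deciding whether a certificate exists.}

Vargas \cite{var} showed that it is NP-hard to decide whether a Lasserre hierarchy has finite convergence. Our second main result is an unconditional lower bound, valid already on the sphere. The class \textsc{Tower} consists of the problems decidable in time $T_{e(L)}$, where $L$ is the input length and $e$ is an elementary function. Hardness refers to elementary reductions \cite{schm}.

\begin{thm}\label{main-hard}
It is \textsc{Tower}-hard to distinguish between the following two cases for a nonnegative quartic form $f$ with integer coefficients and $f(o)=0$:
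\begin{enumerate}[(a)]
\item $f$ is Reznick-certifiable.
\item $f(1,\cdot)$ is not a sum of squares of formal power series.
\end{enumerate}
In particular, no algorithm with elementary running time does so.
\end{thm}

The theorem applies to every property that holds in case (a) and fails in case (b). Examples are finite convergence of \eqref{hierarchy}, the existence of a positive definite multiplier, and the absence of bad points in the sense of Delzell \cite{del,ben}. In contrast, nonnegativity can be decided in polynomial space \cite{can}. So it is provably harder to find out whether the hierarchy ever becomes exact than to answer the question it was designed for.

\subsection*{The method.}

We encode Petri nets by binomials, as Mayr and Meyer \cite{mm} did for ideal membership. Sums of squares allow a step that ideals do not: by the Cauchy--Schwarz inequality, an exponent vector may be replaced by two vectors of which it is the midpoint. This is the step behind Reznick's mediated sets \cite{rez2}. We read it as a fair bet on the contents of the counters.

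Bets let us force a net to toss a coin. Waiting for $N$ heads in a row takes $2^N$ attempts on average, and this yields one exponentiation at the cost of a constant number of variables. The difficulty is that bets can also be used to cheat. We prevent this by storing, next to a counter $c$, the number $c(c+1)/2$. Strict convexity then exposes every bet on $c$.

The recursive use of complementary counters for zero tests goes back to Lipton \cite{lip}. Towers arising from a different kind of branching in Petri nets appear in work of Lazi\'c and Schmitz \cite{ls}. To make all our forms nonnegative, we use the monomials of Motzkin's form \cite{mot}.

\subsection*{Overview.}

Section \ref{sec:review} collects the facts we need on test states and Newton polyhedra. In Section \ref{sec:quartic} we attach a quartic form to a net and relate its certificates to the behaviour of the net. The nets are built in Section \ref{sec:nets} and analyzed in Section \ref{sec:runs}. Section \ref{sec:proofs} completes the proofs.

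\section{Review of test states and Newton polyhedra}\label{sec:review}

A \emph{quadratic module} is a set $Q\subseteq\R[x]$ that contains $1$ and is closed under addition and under multiplication by squares. It is \emph{Archimedean} if it contains $N-\sum x_i^2$ for some $N$. We write $S(Q)$ for the set of points at which all its elements are nonnegative. The main example is
\[Q_{\rm sph}:=\Si+\R[x]\Big(1-\sum x_i^2\Big).\]

\begin{pro}[de Klerk, Laurent and Parrilo {\cite[Proposition 2]{klp}}]\label{sphere}
A form of even degree is Reznick-certifiable if and only if it lies in $Q_{\rm sph}$.
\end{pro}

Let $I$ be an ideal and $u\in I$. A \emph{test state} at $a\in\R^n$ is a linear map $\ph\colon I\to\R$ that is nonnegative on $I\cap Q$ and satisfies $\ph(u)=1$ and
\begin{align}\label{mult}
\ph(cq)=c(a)\ph(q)\qquad(c\in\R[x],\ q\in I).
\end{align}

\begin{thm}[Schweighofer and Vargas {\cite[Section 4]{sv}}]\label{teststates}
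Let $Q$ be an Archimedean quadratic module, let $I$ be the ideal generated by a nonempty set $F$, and let $f,u\in I$. Then $f\in Q$, provided that
\begin{enumerate}[(a)]
\item $f\ge0$ on $S(Q)$,
\item $u$ vanishes at each zero of $f$ in $S(Q)$,
\item $uQ\subseteq Q$,
\item for each $q\in F$ there is $\ep>0$ with $u\pm\ep q\in Q$, and
\item $\ph(f)>0$ for each test state $\ph$ at each zero of $f$ in $S(Q)$.
\end{enumerate}
\end{thm}

We need this only for squares of ideals. Let $G\subseteq\R[x]$ be finite and nonempty, and let $(G)$ be the ideal it generates. A \emph{test functional} for $G$ at $a$ is a linear map $\ph\colon(G)^2\to\R$ that satisfies \eqref{mult} and $\ph(p^2)\ge0$ for all $p\in(G)$. It defines a seminorm $\|p\|:=\ph(p^2)^{1/2}$ on $(G)$, and
\begin{align}\label{seminorm}
\ph(pq)\le\|p\|\,\|q\|,\qquad\|cp\|=|c(a)|\,\|p\|\qquad(p,q\in(G),\ c\in\R[x]).
\end{align}

\begin{cor}\label{criterion}
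Let $Q$ be Archimedean and let $f\in(G)^2$ be nonnegative on $S(Q)$. Suppose that every test functional $\ph$ for $G$ at a zero of $f$ in $S(Q)$ satisfies
\begin{align}\label{test}
\ph(f)\le0\implies\|p\|=0\text{ for all }p\in G.
\end{align}
Then $f\in Q$.
\end{cor}

\begin{proof}
Use Theorem \ref{teststates} with $F=\{pq\mid p,q\in G\}$ and $u=\sum_{p\in G}p^2$. Both $u$ and $u\pm pq$ lie in $\Si$, which gives (c) and (d). Evaluation at a zero of $f$ is a test functional, so \eqref{test} gives (b). A test state is a test functional with $\ph(u)=1$, so \eqref{test} gives (e).
\end{proof}

By a \emph{polyhedron} we always mean a set $\conv(A)+\R_{\ge0}^n$ with $A\subseteq\N_0^n$. By Dickson's lemma it has finitely many vertices, and they lie in $A$. Taking for $A$ the support of a power series $p\in\R[[x]]$ gives its \emph{Newton polyhedron} $\New(p)$. The following facts are standard; for (c) see \cite{rez1}.

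\begin{lem}\label{newton}
\begin{enumerate}[(a)]
\item $\New(\sum_jp_j^2)=2\conv\bigcup_j\New(p_j)$ for finitely many $p_j\in\R[[x]]$.
\item $\New(p)$ does not change if $p$ is multiplied by a unit, or if each $x_i$ is replaced by $x_i$ times a unit.
\item If $p=\sum_jp_j^2$ for polynomials over a formally real field, then the exponents of the $p_j$ lie in half the convex hull of the exponents of $p$.
\end{enumerate}
\end{lem}

\begin{proof}
The polyhedron $\New(p)$ is determined by the orders of $p$ with respect to all positive weight vectors. The operations in (b) preserve these orders. In a sum of squares the parts of least weight cannot cancel, which proves (a). The same argument with arbitrary real weights proves (c).
\end{proof}

\section{From Petri nets to quartic forms}\label{sec:quartic}

\begin{df}
A \emph{net} with $n$ \emph{places} consists of a start vector $\omega\in\N_0^n$ with $|\omega|=1$ and finitely many \emph{rules} $\rho=(a_\rho,b_\rho)\in\N_0^n\times\N_0^n$ with $1\le|a_\rho|,|b_\rho|\le4$. The rule $\rho$ can be \emph{fired} at $v\in\N_0^n$ if $v\ge a_\rho$, and it then takes $v$ to $v-a_\rho+b_\rho$.
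\begin{enumerate}[(a)]
\item A point $w$ has a \emph{move into} $W\subseteq\N_0^n$ if $w=\frac12(w'+w'')$, where each of $w',w''\in\N_0^n$ is taken into $W$ by some rule. We allow $w'=w''$. A \emph{strategy} is a finite set $W\ni\omega$ all of whose points have a move into $W$.
\item A polyhedron $P$ is \emph{invariant} if $\omega\in P$ and each vertex of $P$ is taken into $P$ by some rule.
\end{enumerate}
\end{df}

Fix a net with $n$ places and $m$ rules. We construct a quartic form for which a strategy yields a certificate, and a certificate yields an invariant polyhedron.

Besides $x_1,\dots,x_n$, take \emph{auxiliary variables} $y_1,y_2,y_3$ and $z_{\rho0},z_{\rho1},z_{\rho2}$ for each rule $\rho$. Set
\[Y:=y_1y_2y_3,\quad A_\rho:=z_{\rho0}z_{\rho1}^2,\quad B_\rho:=z_{\rho0}z_{\rho1}z_{\rho2},\quad C_\rho:=z_{\rho0}z_{\rho2}^2,\]
so that
\begin{align}\label{pyth}
(A_\rho-C_\rho)^2+4B_\rho^2=(A_\rho+C_\rho)^2.
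\end{align}
Define
\begin{equation}\label{gens}
\begin{gathered}
g_\rho:=x^{a_\rho}Y-B_\rho,\qquad g_\rho':=x^{b_\rho}Y-A_\rho-C_\rho,\\
m_0:=x^\omega Y,\quad m_1:=x^\omega y_1^2y_2,\quad m_2:=x^\omega y_1y_2^2,\quad m_3:=x^\omega y_3^3.
\end{gathered}
\end{equation}
All monomials here have degree at most $7$ and are cubic in the auxiliary variables.

To lower the degree, factor each monomial $M$ of degree at least two as $M=M'\xi$ with a variable $\xi$. We choose $\xi$ among the $x_i$ whenever possible. Let $\mathcal M$ be the smallest set of monomials that contains all variables and all monomials in \eqref{gens}, and that contains $M'$ along with $M$. It has $O(n+m)$ elements.

The variables of our form are $t$ and $X_M,V_M$ for $M\in\mathcal M$. We list $t$ first, and we identify $X_\xi$ with $\xi$ when $\xi$ is a variable. Let $\mathcal E$ be the set of the quadratic forms
\[tX_M-X_{M'}\xi\quad(\deg M\ge2)\qquad\text{and}\qquad X_M^2+V_M^2-tV_M\quad(M\in\mathcal M).\]
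For a polynomial $p$ in \eqref{gens}, let $\hat p$ be the linear form obtained by replacing each monomial $M$ by $X_M$. The \emph{quartic of the net} is
\begin{align}\label{quartic}
f:=10^4\sum_{e\in\mathcal E}e^2+t^2\Big(20\sum_\rho\big(\hat g_\rho^2+\hat g_\rho'^2\big)+\hat m_1^2+\hat m_2^2+\hat m_3^2-\hat m_0^2\Big).
\end{align}
It has $O(n+m)$ variables and vanishes at $o$. Its coefficients are integers of size $O(\nu)$ if each place occurs in at most $\nu$ rules.

We write $\tilde f$ for $f$ at $t=1$. For $t=1$ we have
\[X_M-M=(X_M-X_{M'}\xi)+\xi(X_{M'}-M').\]
By induction on the degree,
\begin{equation}\label{error}
X_M-M\text{ is a sum of at most six terms }\ (\text{monomial})\cdot e\ \text{ with }e\in\mathcal E.
\end{equation}

\begin{lem}\label{nonneg}
The form $f$ is nonnegative. At each of its real zeros other than the origin, $t\ne0$ and $|X_M|\le|t|$ for all $M$.
\end{lem}

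\begin{proof}
For $t=0$ we have $f\ge\sum_M(X_M^2+V_M^2)^2$. So let $t=1$, and put $R:=\max|X_M|$ and $\ep:=\max_{e\in\mathcal E}|e|$. If $R\ge1$, then $\ep\ge R^2-\frac14\ge\frac34R^2$, and hence $f\ge10^4\ep^2-R^2>0$.

Let $R<1$. By \eqref{error}, $|\hat m_j-m_j|\le6\ep$. Since $m_1m_2m_3=m_0^3$, we have $3m_0^2\le m_1^2+m_2^2+m_3^2$. With $H:=\hat m_1^2+\hat m_2^2+\hat m_3^2$, this gives $|\hat m_0|\le\sqrt{H/3}+12\ep$. Thus $\hat m_0^2\le\frac23H+288\ep^2$, and $f\ge0$.
\end{proof}

\begin{pro}\label{upper}
If the net has a strategy, then $f$ is Reznick-certifiable and $\tilde f$ lies in every Archimedean quadratic module.
\end{pro}

\begin{proof}
Let $W$ be a strategy. Call a pair $(\gamma,\rho)$ with $\gamma\in\N_0^n$ \emph{useful} if $\gamma+b_\rho\in W$. There are finitely many useful pairs. We first work with $t=1$. Let $G$ consist of
\begin{itemize}
\item the elements of $\mathcal E$ and all $\hat g_\rho$, $\hat g_\rho'$ and $\hat m_j$,
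\item the monomials $x^wY$ with $w\in W$, and
\item the monomials $x^\gamma A_\rho$, $x^\gamma B_\rho$ and $x^\gamma C_\rho$ with $(\gamma,\rho)$ useful.
\end{itemize}
Then $\tilde f\in(G)^2$, and $g_\rho,g_\rho'\in(G)$ by \eqref{error}.

Let $\ph$ be a test functional for $G$ at a zero of $\tilde f$. By Lemma \ref{nonneg} and \eqref{seminorm}, multiplication by a monomial in the $x_i$ and the auxiliary variables does not increase $\|\cdot\|$. Put
\[\ep:=\max_{e\in\mathcal E}\|e\|,\qquad\eta:=\max_\rho\max\{\|\hat g_\rho\|,\|\hat g_\rho'\|\},\qquad\mu:=\max_{w\in W}\|x^wY\|.\]
By \eqref{error}, both $\|g_\rho\|$ and $\|g_\rho'\|$ are at most $\eta':=\eta+18\ep$.

Let $(\gamma,\rho)$ be useful. From $x^\gamma(A_\rho+C_\rho)=x^{\gamma+b_\rho}Y-x^\gamma g_\rho'$ and \eqref{pyth} we get
\begin{align}\label{step}
\|x^\gamma(A_\rho-C_\rho)\|^2+4\|x^\gamma B_\rho\|^2=\|x^\gamma(A_\rho+C_\rho)\|^2\le(\mu+\eta')^2.
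\end{align}
Hence the element $x^{\gamma+a_\rho}Y=x^\gamma g_\rho+x^\gamma B_\rho$ of $(G)$ has seminorm at most $\frac12\mu+\frac32\eta'$. Each $w\in W$ is the midpoint of two points $w',w''$ of this form $\gamma+a_\rho$, so
\[\|x^wY\|^2=\ph\big(x^{w'}Y\cdot x^{w''}Y\big)\le\big(\tfrac12\mu+\tfrac32\eta'\big)^2.\]
Taking the maximum over $w$ gives $\mu\le3\eta'$. As $\omega\in W$, it follows that
\[\|\hat m_0\|\le\mu+6\ep\le3\eta+60\ep,\qquad\text{so}\qquad\|\hat m_0\|^2\le18\eta^2+7200\ep^2.\]
Therefore
\[\ph(\tilde f)\ge2800\ep^2+2\eta^2+\|\hat m_1\|^2+\|\hat m_2\|^2+\|\hat m_3\|^2.\]
If $\ph(\tilde f)\le0$, then all terms on the right vanish. Then $\mu=\|\hat m_0\|=0$, and \eqref{step} shows that the remaining elements of $G$ have seminorm zero too. This is \eqref{test}, and Corollary \ref{criterion} gives the claim on $\tilde f$.

Now let $G^*$ be the same list of polynomials with $t$ restored in $\mathcal E$. It consists of forms, and $f\in(G^*)^2$. Let $\ph$ be a test functional for $G^*$ at a zero $a$ of $f$ on the sphere. Then $t(a)\ne0$ by Lemma \ref{nonneg}. The formula $\ph(q/t^j):=\ph(q)/t(a)^j$ extends $\ph$ to the localization of $(G^*)^2$ at $t$. Its restriction to degree zero is a test functional for $G$ at the zero of $\tilde f$ given by $a/t(a)$. The values of the two functionals on $f$ and $\tilde f$, and on the squares of corresponding generators, differ by positive factors. So \eqref{test} holds for $f$ and $G^*$. Hence $f\in Q_{\rm sph}$, and Proposition \ref{sphere} applies.
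\end{proof}

\begin{pro}\label{lower}
Suppose that $\tilde f=\sum_jw_jp_j^2$ with finitely many formal power series $w_j,p_j$ such that $w_j(0)>0$. Then the net has an invariant polyhedron $P$. If the $p_j$ are polynomials of degree at most $D$, then $P$ can be chosen so that all coordinates of its vertices are at most $8D+4$.
\end{pro}

\begin{proof}
Let $v(s):=\frac12(1-\sqrt{1-4s^2})=s^2+s^4+\cdots$, which satisfies $s^2+v^2=v$. The substitution $X_M\mapsto M$, $V_M\mapsto v(M)$ kills $\mathcal E$. It sends $\tilde f$ to
\[F:=20\sum_\rho\big(g_\rho^2+g_\rho'^2\big)+m_1^2+m_2^2+m_3^2-m_0^2.\]
Thus $F$ is the sum of the squares of the images of the series $\sqrt{w_j}\,p_j$. Grade by the degree in the auxiliary variables, with coefficients in $\R[[x]]$. Since $F$ is homogeneous of degree six and parts of least degree cannot cancel, these images have no terms of degree below three. Their cubic parts $q_j$ satisfy
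\begin{align}\label{sos}
F=\sum_jq_j^2.
\end{align}

We determine the auxiliary monomials that can occur in $q_j$. By Lemma \ref{newton}(c), their exponents are convex combinations of those of $y_1^2y_2$, $y_1y_2^2$, $y_3^3$ and of the $A_\rho,C_\rho$. The total weight of $A_\rho$ and $C_\rho$ in such a combination is the exponent of $z_{\rho0}$, so it is $0$ or $1$. The only possible monomials are therefore
\begin{align}\label{list}
y_1^2y_2,\quad y_1y_2^2,\quad y_3^3,\quad Y,\quad A_\rho,\quad B_\rho,\quad C_\rho.
\end{align}

The products of two monomials from \eqref{list} are pairwise distinct, except that $A_\rho C_\rho=B_\rho^2$. So \eqref{sos} stays true when these monomials are replaced by any elements of an $\R[[x]]$-algebra that satisfy these relations. We use the algebra obtained by adjoining elements $\delta_\rho$ with $\delta_\rho^2=x^{2b_\rho}-4x^{2a_\rho}$. It is a free module on the squarefree products of the $\delta_\rho$. Replace the first three monomials in \eqref{list} by $0$, and let
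\[Y\mapsto1,\qquad B_\rho\mapsto x^{a_\rho},\qquad A_\rho\mapsto\tfrac12(x^{b_\rho}+\delta_\rho),\qquad C_\rho\mapsto\tfrac12(x^{b_\rho}-\delta_\rho).\]
Then $F\mapsto-x^{2\omega}$ and $q_j\mapsto K_j+\sum_\rho H_{j\rho}\delta_\rho$ with $K_j,H_{j\rho}\in\R[[x]]$. Here $2H_{j\rho}$ is the difference of the coefficients of $A_\rho$ and $C_\rho$ in $q_j$. Comparing the coefficients of the basis element $1$ in \eqref{sos} gives
\begin{align}\label{flow}
x^{2\omega}+\sum_jK_j^2+\sum_{j,\rho}\big(x^{b_\rho}H_{j\rho}\big)^2=4\sum_{j,\rho}\big(x^{a_\rho}H_{j\rho}\big)^2.
\end{align}

Let $P:=\conv\bigcup_{j,\rho}\big(a_\rho+\New(H_{j\rho})\big)$. By \eqref{flow} and Lemma \ref{newton}(a), $P$ contains $\omega$ and all the sets $b_\rho+\New(H_{j\rho})$. Each vertex of $P$ has the form $a_\rho+\gamma$, where $\gamma$ is a vertex of some $\New(H_{j\rho})$. The rule $\rho$ takes it to $b_\rho+\gamma\in P$. So $P$ is invariant.

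Now let $\deg p_j\le D$. By our choice of factorizations, an element $M\in\mathcal M$ involving some $x_i$ either equals $x_i$ or is cubic in the auxiliary variables. In the latter case $v(M)$ does not contribute to $q_j$. Hence $H_{j\rho}$ is a unit times a polynomial of degree at most $4D$ in the $x_i$ and $v(x_i)$. Substitute
\[x_i=\frac{\theta_i}{1+\theta_i^2},\qquad\text{so that}\qquad v(x_i)=\frac{\theta_i^2}{1+\theta_i^2}.\]
Then $H_{j\rho}$ becomes a unit times a polynomial of degree at most $8D$ in each $\theta_i$. By Lemma \ref{newton}(b), the vertices of $\New(H_{j\rho})$ have coordinates at most $8D$. Since $|a_\rho|\le4$, the claim follows.
\end{proof}

\section{Nets that count to a tower}\label{sec:nets}

We describe our nets by programs. The net of level $k$ is made of procedures $\op P_0,\dots,\op P_k$ and a main program. The procedure $\op P_{i+1}$ calls only $\op P_i$, and the main program calls only $\op P_k$.

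\subsection*{Programs.}

A program is a finite directed graph, whose nodes we call \emph{lines}, together with its own \emph{counters}. Each line and each counter is a place. We write a rule $(a,b)$ as $a\to b$, with $a$ and $b$ sums of places. The start vector $\omega$ is the first line of the main program. If several edges leave a line, any of them may be taken.

The procedure $\op P_i$ has an entry line $\op{in}_i$ and an exit line $\op{out}_i$. No edge leaves $\op{out}_i$. The only edge leaving $\op{in}_i$ is the \emph{tick}, which ends at a line $\op{in}_i'$. Every other edge, from $\ell$ to $\ell'$ say, is of one of two kinds.
\begin{itemize}
\item An \emph{update} adds a fixed integer vector to the counters of the program. If $u^+$ and $u^-$ are the positive and negative parts of this vector, the rule is $\ell+u^-\to\ell'+u^+$.
\item A \emph{call} is written $c\pe T_i$ or $c\me T_i$, where $c$ is a counter of the program. It has a new \emph{call place} $\kappa$. The rules for $c\pe T_i$ are
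\[\ell\to\op{in}_i+\kappa,\qquad\op{in}_i+\kappa\to\op{in}_i'+\kappa+c,\qquad\op{out}_i+\kappa\to\ell'.\]
For $c\me T_i$, the term $c$ moves to the left side of the second rule.
\end{itemize}
So a call runs $\op P_i$, and each tick changes $c$ by one. There are no other rules. Every rule removes exactly one token from a line and puts exactly one token on a line.

The instruction $\op{loop}\{\dots\}$ repeats its body any number of times, possibly zero. It has a line of its own, which is entered by an empty update. Jumps are empty updates as well. Changes listed within one pair of parentheses form a single update.

\subsection*{Registers and coins.}

Consider a program that calls $\op P_i$, and put $N:=T_i$. The \emph{test} $[c\ge N]$ is the call $c\me N$ followed by the call $c\pe N$. A \emph{register} consists of five counters $c,\bar c,d,\bar d,s$. Its operations use the macro
\begin{align*}
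\op{add}^\pm:\quad&\op{loop}\{(c\me1,\ \bar c\pe1,\ d\pe1,\ \bar d\me1,\ s\mathrel{\pm}=1)\};\ [\bar c\ge N];\\
&\op{loop}\{(c\pe1,\ \bar c\me1,\ d\me1,\ \bar d\pe1)\};\ [\bar d\ge N],
\end{align*}
and they are the following:
\begin{align*}
\op{open}&:\ \bar c\pe N;\ \bar d\pe N,&\op{close}&:\ \bar c\me N;\ \bar d\me N,\\
\op{zero}&:\ [\bar c\ge N],&\op{full}&:\ [c\ge N],\\
\op{inc}&:\ (c\pe1,\ \bar c\me1);\ \op{add}^+,&\op{dec}&:\ \op{add}^-;\ (c\me1,\ \bar c\pe1).
\end{align*}
Put $\Delta(c):=c(c+1)/2$. Between operations, the intended state of an open register is
\begin{align}\label{intended}
\bar c=N-c,\qquad d=0,\qquad\bar d=N,\qquad s=\Delta(c).
\end{align}
When its loops are run to exhaustion, $\op{add}^\pm$ changes $s$ by $\pm c$ and restores the other counters. So $\op{inc}$ and $\op{dec}$ preserve \eqref{intended}.

A \emph{toss} uses two further counters $p,q$. It is the update $(p\pe1,\ q\pe1)$, followed by either $(p\me2)$, called \emph{heads}, or $(q\me2)$, called \emph{tails}.

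\subsection*{The procedures.}

The procedure $\op P_0$ consists of its tick alone, so $\op{in}_0'=\op{out}_0$. The procedure $\op P_{i+1}$ has one register with $N=T_i$ and one pair $p,q$. It reads as follows.
\begin{enumerate}[1:]
\item Tick; $\op{open}$.
\item Either perform $\op{full}$ and go to 4, or toss. On heads, perform $\op{inc}$ and go to 2. On tails, go to 3.
\item $\op{loop}\{\op{dec}\}$; $\op{close}$; go to 1.
\item $\op{loop}\{\op{dec}\}$; $\op{close}$; exit.
\end{enumerate}
Each procedure contributes a bounded number of places and rules. Each side of a rule has between one and four tokens.

Say that $z\in\N_0^n$ \emph{leads to} $z'$ if there is a finite set $W\ni z,z'$ in which every point other than $z'$ has a move into $W$. This relation is transitive.

\begin{lem}\label{honest}
Let $z$ have its line token at the start of a call $c\mathrel{\pm}=T_i$, and let the counters of $\op P_0,\dots,\op P_i$ be empty in $z$. For the sign $-$, assume that $c\ge T_i$. Then $z$ leads to the point obtained from $z$ by moving the line token to the end of the call and changing $c$ by $\pm T_i$.
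\end{lem}

\begin{proof}
This is clear for $i=0$. Assume it for $i$, put $N=T_i$, and consider a call of $\op P_{i+1}$. We refer to the counter changed by this call as the \emph{target}, and we denote its initial value by $c_0$. By induction, all register operations can be carried out as intended, maintaining \eqref{intended}.

We arrange that the target has the value $c_0\pm2^j$ whenever we are at step 2 with register value $j$. This holds with $j=0$ after the tick. If $j<N$, we toss. After the first update of the toss, the triple $(p,q,\text{target})$ is
\[(1,1,c_0\pm2^j)=\tfrac12(2,0,c_0\pm2^{j+1})+\tfrac12(0,2,c_0).\]
Both points on the right are nonnegative. At the first we fire heads and come back to step 2 with register value $j+1$. At the second we fire tails, empty and close the register, and come back to the very point at which step 1 began. If $j=N$, we perform $\op{full}$, empty and close the register, and return with target $c_0\pm2^N=c_0\pm T_{i+1}$. Only finitely many points occur in this description, and they form the required set $W$.
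\end{proof}

\section{Random runs in an invariant polyhedron}\label{sec:runs}

Let $P$ be an invariant polyhedron for a net as in Section \ref{sec:nets}, with any main program. We show that $P$ has to follow the intended computation.

For each vertex of $P$, fix a rule that takes it into $P$. Every point $z\in P$ dominates a convex combination of vertices, so we can draw a random vertex with expectation at most $z$. Draw $v_0$ in this way from $z=\omega$. Given $v_j$, fire its rule $(a,b)$ and draw $v_{j+1}$ from $z=v_j-a+b$. We call $(v_j)_{j\ge0}$ the \emph{random run}. It never stops, it is bounded, and
\begin{align}\label{drift}
\E[v_{j+1}\mid v_0,\dots,v_j]\le v_j+(b-a).
\end{align}
We call $b-a$ the \emph{nominal change}. Statements about the run hold almost surely, and expectations are conditional on the past. We use three elementary facts.
\begin{enumerate}[(R1)]
\item An empty place stays empty until a rule puts a token on it.
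\item Let a bounded supermartingale start at $\alpha$ and be at least $\alpha$ at some finite stopping time. Then it equals $\alpha$ up to that time.
\item If a nonnegative supermartingale has drift at most $-1$ at certain steps, then only finitely many such steps occur.
\end{enumerate}
Fact (R1) follows from \eqref{drift}. For (R2), optional stopping shows that the stopped process is at least $\alpha$ at all times, while its mean is at most $\alpha$. In (R3), the expected number of such steps is at most the initial value.

Each $v_j$ has a token on a line, since a rule can be fired at it. By \eqref{drift} and induction, it has exactly one, and this token is on the line where the previous rule put it.

\begin{pro}\label{calls}
Every call of $\op P_i$ in the random run returns. On its return, its call place and the counters of $\op P_i$ are empty. The expected number of ticks of $\op P_i$ during the call is $T_i$.
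\end{pro}

The proof is by induction on $i$. We first draw two consequences from the statement for a fixed $i$, which we assume until the end of the proof of Lemma \ref{registers}. Put $N=T_i$, and consider the program that calls $\op P_i$. We observe the run only at the vertices where an instruction of this program begins. A whole call, and also a whole test, counts as one instruction.

\begin{lem}\label{macro}
For the counters of this program, \eqref{drift} holds from one instruction to the next, where a call $c\mathrel{\pm}=N$ has nominal change $\pm N$ on $c$ and a test has nominal change zero. A call $c\me N$, and hence a test $[c\ge N]$, can begin only at a vertex with $c\ge N$.
\end{lem}

\begin{proof}
During a call, the counters of the calling program are changed only by the ticks of $\op P_i$. Sum \eqref{drift} over the call. Passing to the limit is allowed, since the run is bounded and the number of ticks increases to a random variable of mean $N$. The last assertion follows because $c$ is nonnegative after the call.
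\end{proof}

The next lemma is the point at which cheating by bets is excluded.

\begin{lem}\label{registers}
Suppose that a register is opened while its five counters are empty. Suppose also that it is almost surely closed later, and that in between its counters are used only by $\op{inc}$, $\op{dec}$, $\op{zero}$ and $\op{full}$. Then the following hold.
\begin{enumerate}[(a)]
\item At the beginning of each of these operations, $c$ equals the number of earlier $\op{inc}$ minus the number of earlier $\op{dec}$. The same is true at the beginning of $\op{close}$, and always $0\le c\le N$.
\item $\op{zero}$ begins only if $c=0$, and $\op{full}$ only if $c=N$.
\item After $\op{close}$, the five counters are empty.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{macro}, the sum $c+\bar c$ minus its accumulated nominal change is a bounded supermartingale starting at $0$. Between $\op{open}$ and $\op{close}$, the accumulated nominal change is $N$. When the call $\bar c\me N$ of $\op{close}$ begins, $\bar c\ge N$. So (R2) applies, and it applies likewise to $d+\bar d$. We get
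\begin{align}\label{complement}
c+\bar c=N,\qquad d+\bar d=N
\end{align}
at all observed vertices from the end of $\op{open}$ to the beginning of the respective call in $\op{close}$.

Lemma \ref{macro} now gives (b). It also shows that $c=0$ at the first test of $\op{add}^\pm$ and $d=0$ at the second. By (R1), $d=0$ at the beginning of every operation. Moreover, the nominal changes of $c$ and $\bar c$ are opposite, so \eqref{complement} forces equality in the drift inequality for $c$. The same holds for $d$. Thus $c$ and $d$ are martingales up to their nominal changes.

Let $c_j$ and $s_j$ be the values at the beginning of the $j$-th operation after $\op{open}$, where $\op{close}$ counts as the last operation. Then $c_1=s_1=0$ by (R1). We condition on the past up to the beginning of the $j$-th operation. At that vertex the type of the operation is known.

Suppose it is $\op{inc}$, and let $\nu$ be the number of passes through the first loop of $\op{add}^+$. Up to the first test, the nominal change of $c$ is $1-\nu$, and at that test $c=0$. Hence $\E\nu=c_j+1$. The nominal change of $s$ is $\nu$ and that of $c+d$ is $1$. So
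\[\E c_{j+1}=c_j+1,\qquad\E s_{j+1}\le s_j+c_j+1.\]
For $\op{dec}$, the same argument gives $\E\nu=c_j$ and
\[\E c_{j+1}=c_j-1,\qquad\E s_{j+1}\le s_j-c_j.\]
For $\op{zero}$ and $\op{full}$ we have $\E c_{j+1}=c_j$ and $\E s_{j+1}\le s_j$. Optional stopping is justified here because the counters are bounded and the number of passes is monotone in time.

In every case, $\E s_{j+1}-s_j\le\Delta(\E c_{j+1})-\Delta(c_j)$. Put $S_j:=s_j-\Delta(c_j)$. Since $\Delta$ is quadratic with leading coefficient $\frac12$,
\begin{align}\label{variance}
\E S_{j+1}\le S_j-\tfrac12\operatorname{Var}(c_{j+1}).
\end{align}
So $(S_j)$ is a bounded supermartingale with $S_1=0$. At the beginning of $\op{close}$ we have $c=0$, and hence $S_j=s_j\ge0$. By (R2), all $S_j$ vanish. Then all the variances in \eqref{variance} vanish, so each $c_{j+1}$ equals its conditional mean. This proves (a).

Finally, $c=d=s=0$ at the beginning of $\op{close}$. Each of its two calls begins with the value $N$ in its counter and therefore leaves a value of mean at most $0$. This proves (c).
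\end{proof}

\begin{proof}[Proof of Proposition \ref{calls}]
For fixed $i$, we treat the calls of $\op P_i$ in the order in which they occur. By (R1), we may then assume that the counters of $\op P_i$ and all call places of calls of $\op P_i$ are empty when the call begins. Only the call place $\kappa$ of the present call receives a token, so only its tick rule and its return rule can be fired.

If the call returns almost surely, then (R2) shows that $\kappa$ holds exactly one token until the return, which removes it. It remains to prove the other assertions. They are clear for $\op P_0$. Assume the proposition for $i$, put $N=T_i$, and consider $\op P_{i+1}$. A \emph{round} lasts from step 1 to the end of the next $\op{close}$. Suppose that the counters of $\op P_{i+1}$ are empty at the start of a round.

We first show that the round ends, using Lemma \ref{macro} and (R3). Each loop in $\op{add}^\pm$ ends, because every pass lowers $c$ or $d$ nominally by one. During step 2, each $\op{inc}$ lowers $\bar c+\bar d$ nominally by one, and no instruction raises this sum. During $\op{loop}\{\op{dec}\}$, the same holds for $\op{dec}$ and $c+d$. As the run never stops, it passes through $\op{close}$. So Lemma \ref{registers} applies to the round.

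Next consider a toss that begins with $p=q=0$. At the vertex after its first update, $\E p\le1$ and $\E q\le1$. Heads needs $p\ge2$, tails needs $q\ge2$, and one of the two is fired. Hence each has probability exactly $\frac12$, and $(p,q)$ is $(2,0)$ or $(0,2)$ accordingly. Afterwards $p=q=0$ again.

By Lemma \ref{registers}, $\op{full}$ cannot be chosen after fewer than $N$ heads. After $N$ heads it must be chosen, since a further toss would lead with probability $\frac12$ to the register value $N+1$. So the round goes through step 4 with conditional probability exactly $2^{-N}$. In either case it ends with all counters of $\op P_{i+1}$ empty. The number of rounds, which is the number of ticks, is therefore geometrically distributed with mean $2^N=T_{i+1}$.
\end{proof}

\section{Lower bounds for degrees and for deciding finite convergence}\label{sec:proofs}

We write $\op{idle}$ for a line whose only edge is an empty update to itself.

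\begin{proof}[Proof of Theorem \ref{main-degree} and Corollary \ref{main-putinar}]
Put $l:=k+4$, so that $T_l\ge8T_k+20$. Take the net of level $l$ with main program
\[c\pe T_l;\quad c\me T_l;\quad\op{idle}.\]
It has $O(k)$ places and rules, and each place occurs in a bounded number of rules. So its quartic $f$ has $O(k)$ variables and bounded integer coefficients.

By Lemma \ref{honest}, $\omega$ leads to a point with its line token on $\op{idle}$, and this point has a move to itself. So the net has a strategy. By Proposition \ref{upper}, $f$ is Reznick-certifiable and $\tilde f$ lies in every Archimedean quadratic module.

Let $\tilde f=\sum_jw_jp_j^2$, where the $w_j$ are power series with $w_j(0)>0$ and the $p_j$ are polynomials of degree at most $D$. Let $P$ be the invariant polyhedron from Proposition \ref{lower}. By Proposition \ref{calls}, the random run in $P$ reaches the call $c\me T_l$. By Lemma \ref{macro}, it is then at a vertex with $c\ge T_l$. Hence
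\[8D+4\ge T_l,\qquad\text{and so}\qquad D\ge T_k+2.\]
This proves Corollary \ref{main-putinar}.

Finally, let $hf=\sum_jp_j^2$ for a form $h$ with $h(o)\ne0$. Since $f$ is positive on a dense set, $h(o)>0$. Set $t=1$ and take $w_j=1/h$ and $D=\frac12\deg h+2$. Then $\deg h\ge2T_k$.
\end{proof}

A \emph{two-counter machine} is a deterministic program whose instructions either increment a counter and jump, or test a counter for zero, decrement it if it is positive, and jump according to the outcome. It starts with both counters at zero. Such machines simulate Turing machines with elementary overhead \cite{min}. The following problem is therefore \textsc{Tower}-hard (see \cite{schm}): given a machine and a number $k$ in unary, does the machine halt within $T_k$ steps? By the time hierarchy theorem, it has no algorithm with elementary running time.

\begin{proof}[Proof of Theorem \ref{main-hard}]
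Given a machine and $k$, we use the net of level $k$ with the following main program. It opens three registers with $N=T_k$, one for each counter of the machine and one as a clock. For each step of the machine, it first performs $\op{inc}$ on the clock. It then simulates an increment by $\op{inc}$, and a conditional instruction by a choice between $\op{zero}$ and $\op{dec}$, followed by the corresponding jump. When the machine halts, the program performs $\op{loop}\{\op{dec}\}$ and $\op{close}$ on each register and goes to $\op{idle}$.

The quartic $f$ of this net can be computed in polynomial time. It vanishes at $o$, and it is nonnegative by Lemma \ref{nonneg}.

If the machine halts within $N$ steps, then no register exceeds $N$ in the intended computation. Lemma \ref{honest} gives a strategy, and $f$ is Reznick-certifiable by Proposition \ref{upper}.

Conversely, suppose that $\tilde f$ is a sum of squares of formal power series. By Proposition \ref{lower} there is an invariant polyhedron, and we consider its random run. Each simulated step lowers the sum $\bar c+\bar d$ of the clock nominally by one, and nothing raises it during the simulation. By (R3), only finitely many steps are simulated. All the other loops end, as in the proof of Proposition \ref{calls}. Since the run never stops, it reaches the halting instruction and closes all three registers.

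Now Lemma \ref{registers} applies to each register. It shows that $\op{zero}$ is chosen only at value $0$, that $\op{dec}$ is chosen only at a positive value, and that the clock never exceeds $N$. So the simulation is faithful, and the machine halts within $N$ steps.
\end{proof}

\begin{rem}
Two questions are not answered here. First, we prove no upper bound. We do not know whether, for Reznick-certifiable quartics with bounded integer coefficients, $r(f)$ is always at most a tower of height $O(n)$. Second, the forms \eqref{quartic} are not even, so our lower bounds do not apply to the quartics associated with copositive matrices.
\end{rem}

\end{document}
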